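# Logarithm laws for arbitrary subgroups and lattice points in arbitrary sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a congruence lattice in a semisimple group $G$, and let $S\subset G$ be any Borel set of matrices of norm at most $R$. We prove that if the volume of $S$ exceeds a fixed power of $\log R$, then a random translate $g'\Gamma g^{-1}$ has asymptotically the expected number of points in $S$. This gives a shrinking target theorem with no assumption on decay of correlations. It also shows that generic $\Gamma$-orbits in $G/H$ have the optimal Diophantine exponent for every closed subgroup $H$ of positive growth exponent, which removes the temperedness hypothesis from a theorem of Ghosh, Gorodnik and Nevo. The proof combines Hecke operators with the determinant method.

## §1. Introduction

**1.1.** We start from two known theorems of Borel–Cantelli type. The older one is due to W. Schmidt.

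**Theorem** [S]. *Let $n\ge3$, and let $\{S_t\}$ be an increasing family of Borel subsets of $\mathbb R^n$ whose volumes are finite and tend to infinity. Then for almost every unimodular lattice $\Lambda$ and every $\varepsilon>0$,*
$$\#(\Lambda\cap S_t)=\operatorname{vol}(S_t)+O\big(\operatorname{vol}(S_t)^{1/2+\varepsilon}\big).$$

**1.2.** The other is the theorem from which Kleinbock and Margulis derived their logarithm laws.

**Theorem** [KM]. *Let $\Gamma$ be an irreducible lattice in a connected semisimple Lie group $G$ without compact factors. Suppose that $f_t\in G$ satisfy $\sup_t\sum_s e^{-\beta\operatorname{dist}(f_s,f_t)}<\infty$ for all $\beta>0$. Let $A_t$ be super-level sets of a distance-like function on $G/\Gamma$, with $\sum\mu(A_t)=\infty$. Then for almost every $x$ one has $f_tx\in A_t$ infinitely often.*

In Schmidt's theorem only the volume matters. The proof of Theorem 1.2 smooths the targets and uses decay of correlations, so it needs regular targets and rapidly diverging $f_t$. In [KM, §10.2] it is asked what happens for balls shrinking to a point. Answers are known for diagonalizable flows on compact quotients [D], and for many flows when the targets are invariant under a maximal compact subgroup [KY].

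**1.3.** The general form of the question is how fast a typical orbit of a closed subgroup $H\subset G$ approaches a typical point of $G/\Gamma$. Equivalently, one asks how dense a typical $\Gamma$-orbit is in $G/H$. The pigeonhole principle limits the possible rate.

Ghosh, Gorodnik and Nevo [GGN1, GGN2] proved that the pigeonhole rate is attained when averages over balls in $H$ have square-root cancellation in $L^2(G/\Gamma)$, as happens when $H$ is semisimple and its action is tempered. This hypothesis is often false, and in other cases it is an instance of the Ramanujan conjecture. Density theorems for the automorphic spectrum have replaced it in two situations. Jana and Kamber [JK] treated $SL_n(\mathbb Z[1/p])$ acting on the symmetric space for $n\le3$, and conditionally for larger $n$. Frączyk, Gorodnik and Nevo [FGN] treated quaternionic lattices acting on products of hyperbolic spaces.

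We show that no such hypothesis is needed. The reason is that, up to a power of a logarithm, Schmidt's theorem has an analogue in $G$.

**1.4.** Let $k$ be a number field and $\mathbf G\subset SL_{n_0}$ a simply connected, absolutely almost simple $k$-group. Let $\Sigma$ be a finite set of places containing the archimedean ones, such that
$$G=\prod_{v\in\Sigma}\mathbf G(k_v)$$
is noncompact. For $g\in G$ let $\|g\|$ be the largest normalized absolute value of a matrix entry of $g$. For $S\subset G$ put $\|S\|=\sup_{g\in S}\|g\|$.

A *congruence lattice of level* $\mathfrak n$ is a subgroup $\Gamma\subset\mathbf G(\mathcal O_\Sigma)$ containing the kernel of reduction modulo the ideal $\mathfrak n$. It may be uniform or not. We write $|\mathfrak n|$ for the norm of $\mathfrak n$. Let $m$ be the Haar measure on $G$ for which $X=G/\Gamma$ has volume one, and let $\mu$ be the induced measure on $X$. For $x=g\Gamma$ and $y=g'\Gamma$ put
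$$N_S(x,y)=\#\{s\in S\mid sx=y\}=\#(S\cap g'\Gamma g^{-1}).$$
The mean value of $N_S$ is $m(S)$. Our main result is the following.

**Theorem.** *There is a constant $C\ge1$, depending only on $\mathbf G\subset SL_{n_0}$ and $\Sigma$, with the following property. Let $\Gamma$ be a congruence lattice of level $\mathfrak n$, let $S\subset G$ be a Borel set, and let $R\ge\max(3,\|S\|,|\mathfrak n|)$. If $m(S)\ge(\log R)^C$, then*
$$\iint_{X\times X}\Big|\frac{N_S(x,y)}{m(S)}-1\Big|\,d\mu(x)\,d\mu(y)\le C\,m(S)^{-1/C}.\tag{1.1}$$

Nothing is assumed about the shape of $S$. Since $N_S$ is an integer, the left side cannot be small when $m(S)$ is small. Thus the volume hypothesis is sharp up to the power of $\log R$.

In the rest of the introduction $\Gamma$ is a fixed congruence lattice and $C$ is the constant above.

**1.5. Theorem.** *Let $\{S_t\}$ be an increasing family of bounded Borel subsets of $G$. Suppose that $m(S_t)\to\infty$, and that $m(S_t)\ge(\log\|S_t\|)^{C+1}$ for large $t$. Then for almost every $(x,y)$,*
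$$N_{S_t}(x,y)=m(S_t)+O\big(m(S_t)^{1-1/(3C)}\big).$$

**1.6.** When $\Sigma$ consists of the archimedean places, $G$ is a Lie group. We then fix a right invariant Riemannian metric on $G$, use the induced metric on $X$, and write $B(r)\subset G$ for the ball of radius $r$ about the identity.

**Corollary.** *Let $G$ be a Lie group. Let $f_t\in G$ satisfy $\inf_{s\ne t}\operatorname{dist}(f_s,f_t)>0$, and let $r_t\to0$. Suppose that $E_T=\sum_{t\le T}m(B(r_t))$ is at least $(\max_{t\le T}\log\|f_t\|)^{C+2}$ for large $T$. Then for almost every $(x,y)$,*
$$\#\{t\le T\mid \operatorname{dist}(f_tx,y)<r_t\}=E_T+O\big(E_T^{1-1/(3C)}\big).$$
*In particular, every separated sequence with $\|f_t\|\le t^{O(1)}$ for large $t$ obeys the logarithm law*
$$\limsup_{t\to\infty}\frac{-\log\operatorname{dist}(f_tx,y)}{\log t}=\frac1{\dim G}\qquad\text{for almost every }(x,y).$$

This applies, for instance, to a unipotent flow sampled along any increasing integer sequence of polynomial growth. It complements Theorem 1.2: the growth condition excludes $f_t=a^t$ with $a$ diagonalizable, the case in which mixing is effective.

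**1.7.** We now answer the question of §1.3. Let $H$ be a closed subgroup of $G$ containing all the nonarchimedean factors, if there are any. Then $Y=G/H$ is a manifold. Assume $\dim Y>0$, and give $Y$ any Riemannian metric. Let $\nu$ be a right Haar measure on $H$, and put $H_T=\{h\in H\mid\|h\|\le T\}$. As in [FGN], we assume that the growth exponent
$$a=\lim_{T\to\infty}\frac{\log\nu(H_T)}{\log T}$$
exists and is positive. The group $H$ need not be reductive, unimodular or connected.

**Theorem.** (a) *For almost every $(u,v)\in Y\times Y$,*
$$\min_{\gamma\in\Gamma,\ \|\gamma\|\le T}\operatorname{dist}(\gamma u,v)=T^{-a/\dim Y+o(1)}\qquad(T\to\infty).$$

(b) *If $G$ is a Lie group, then for almost every $(x,y)\in X\times X$,*
$$\lim_{T\to\infty}\frac{-\log\operatorname{dist}(H_Tx,y)}{\log T}=\frac a{\dim Y}.$$

(c) *Both statements hold for any lattice $\Gamma'$ commensurable with $\Gamma$, provided some compactly supported probability measure on $H$ acts with norm less than one on the functions of mean zero in $L^2(G/\Gamma')$.*

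For Lie groups, the proviso in (c) holds whenever $H$ contains a noncompact simple Lie subgroup, by the strong spectral gap ([KM, Theorem 1.12], [KS]). In view of the Arithmeticity Theorem, for such $H$ the result covers all irreducible lattices of higher rank.

**1.8. Examples.** If $G=G_1\times G_2$ with $G_1$ archimedean and $H=G_2$ noncompact, part (a) gives the optimal exponent of approximation in $G_1$ by the projection of $\Gamma$. This covers every type of $\mathbf G$, and it includes approximation of real points by points of $\mathbf G(\mathcal O_\Sigma)$.

Next take $\Gamma=SL_n(\mathbb Z)$ and $H=SO(p,q)$, with $1\le p\le q$ and $n=p+q\ge3$. Here $a=p(q-1)$. So for almost every pair $\Phi,\Phi'$ of unimodular quadratic forms of signature $(p,q)$,
$$\min_{\|\gamma\|\le T}\|\Phi\circ\gamma-\Phi'\|=T^{-\frac{2p(q-1)}{(n-1)(n+2)}+o(1)}.$$

**1.9.** The proof of Theorem 1.4 does not estimate the second moment of $N_S$. It studies the *fibers* $\{s\in S\mid sx=y\}$ as finite sets of rational points, and it uses the spectral gap only at auxiliary primes.

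After the preliminaries of §2, we show in §3 that a typical fiber does not concentrate on a subvariety. Such a subvariety would persist when $x$ is replaced by a Hecke neighbor, and the spectral gap forbids this. In §4 we deduce that typical fibers are well spread modulo some prime. In §5 this is turned first into an upper bound for $N_S$, and then into (1.1). The remaining theorems are proved in §6.

Several ingredients have well known sources. Section 3 is in the spirit of Furstenberg's proof of the Borel density theorem [F], and of the use of Hecke correspondences against concentration in [BL]. Section 4 uses the determinant method of Bombieri–Pila and Heath-Brown [BP, HB], with many primes at once as in Salberger's work [Sa]. The principle that a set badly distributed modulo many primes must be algebraic is due to Helfgott–Venkatesh and Walsh [HV, W]. The last step of §5 is a variant of the multiplicity argument of Sarnak and Xue [SX].

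## §2. Fibers and Hecke operators

**2.1.** In §§2–5 all constants depend only on $\mathbf G\subset SL_{n_0}$ and $\Sigma$, and $d=\dim\mathbf G$. We fix a bounded Borel set $S\subset G$ of positive measure.

Write $\mathbf G(\mathbb A)=G\times G^\Sigma$ for the adelic group. Let $\Omega=\mathbf G(\mathbb A)/\mathbf G(k)$, with its invariant probability measure $\mu$. For a compact open subgroup $K\subset G^\Sigma$, strong approximation [PR, Theorem 7.12] gives $K\backslash\Omega=G/\Gamma_K$, where $\Gamma_K=\mathbf G(k)\cap K$. Let $m_K$ be the Haar measure on $G$ for which $\Gamma_K$ has covolume one. For $x,y\in\Omega$ put
$$F_K(x,y)=\{s\in S\mid sx\in Ky\},\qquad f_K(x,y)=\frac{|F_K(x,y)|}{m_K(S)}.$$
The left side of (1.1) for $\Gamma=\Gamma_K$ is $\|f_K-1\|_1$, the norm being taken on $\Omega\times\Omega$.

If $x=g\mathbf G(k)$ and $y=g'\mathbf G(k)$, an element $s\in S$ lies in $F_K(x,y)$ exactly when
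$$(s,\kappa)=g'\gamma g^{-1}\quad\text{for some }\kappa\in K,\ \gamma\in\mathbf G(k).\tag{2.1}$$
Any one component of $s$ determines $\gamma$, and hence $\kappa$. For an open subgroup $J\subset K$, the cosets $\kappa J$ divide $F_K(x,y)$ into at most $[K:J]$ classes, which we call *$J$-classes*. The $J$-class of $s$ is $F_J(x,sx)$.

**2.2.** Choose $x\in\Omega$ and $s\in S$ independently and uniformly. We write $\mathbb P$ and $\mathbb E$ for the resulting probability and expectation. Suppose that subsets $B(x,y)\subset F_K(x,y)$ depend measurably on $x$ and $Ky$. Unfolding gives
$$\mathbb P\big(s\in B(x,sx)\big)=\iint\frac{|B(x,y)|}{m_K(S)}\,d\mu\,d\mu=\mathbb E\,\frac{|B(x,sx)|}{|F_K(x,sx)|}.\tag{2.2}$$
In words, $s$ is uniformly distributed in its own fiber.

The function $f_K$ is $K$-invariant and has integral one in each variable separately. Let $\Pi_K$ denote averaging over $K$; on functions of $(x,y)$ it acts in $y$. For $J\subset K$ we have $m_J=m_K/[K:J]$, so
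$$f_K=\Pi_Kf_J,\qquad f_J\le[K:J]f_K.\tag{2.3}$$
Since $G^\Sigma$ commutes with $G$, for $c\in G^\Sigma$ we have
$$F_K(cx,cy)=F_{c^{-1}Kc}(x,y),\qquad f_K(cx,cy)=f_{c^{-1}Kc}(x,y).\tag{2.4}$$

**2.3.** For a prime $p\notin\Sigma$ of $k$, let $q=q_p$ be its norm. Put $K_p=\mathbf G(k_p)\cap SL_{n_0}(\mathcal O_p)$, and let $K_p(e)$ be the kernel of reduction modulo $p^e$. We say that $K$ has *level* $\mathfrak n$ if $K\subset\prod K_p$ and $K$ contains the kernel of reduction modulo $\mathfrak n$. Every congruence lattice of level $\mathfrak n$ is $\Gamma_K$ for such a $K$.

Fix a finite Galois extension of $k$ over which $\mathbf G$ splits. Apart from a fixed finite set, every prime $p$ that splits completely in it has the property that the closure of $\mathbf G$ in $SL_{n_0}$ is a split Chevalley group over $\mathcal O_p$. Call such a prime *good* if it does not divide $\mathfrak n$. For good $p$ we have $K=K^p\times K_p$, with $K^p$ a group at the remaining primes, and the following standard facts hold.

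(a) $[K_p:K_p(e)]\ll q^{de}$.

(b) There are $c_1=1,c_2,\dots,c_q\in\mathbf G(k_p)$ such that $c_i^{-1}c_j\notin K_p$ for $i\ne j$, and all the groups $c_i^{\pm1}K_pc_i^{\mp1}$ contain $K_p(2n_0)$. Indeed, take the values of a root homomorphism at representatives of $p^{-1}\mathcal O_p/\mathcal O_p$.

(c) There is a compact open subgroup $K'_p\supset K_p(1)$ with $[K'_p:K'_p\cap K_p]=q+1$. Indeed, take the group generated by the standard Iwahori subgroup and the affine simple reflection [IM].

All estimates will be expressed through one parameter $Q$. Call $Q$ *admissible* for $K$ if it exceeds a sufficiently large constant and
$$Q\ge\log\|S\|,\qquad Q\ge\log|\mathfrak n|.$$
For admissible $Q$ and any $P\ge Q^2$, the Chebotarev theorem gives
$$\sum_{p\text{ good},\ P<q_p\le2P}\log q_p\gg P.\tag{2.5}$$

**2.4.** The only spectral input in the proof of Theorem 1.4 is the following known bound; compare [COU].

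**Theorem** [O, GJ, JL]. *There is $\eta\in(0,1]$ such that for every good $p$, every $c\in\mathbf G(k_p)\smallsetminus K_p$, and all real $K_p$-invariant $\varphi,\psi\in L^2(\Omega)$,*
$$|\langle c\varphi,\psi\rangle-\mu(\varphi)\mu(\psi)|\ll q^{-\eta}\|\varphi\|_2\|\psi\|_2.\tag{2.6}$$

Indeed, $\mathbf G(k_p)$ acts ergodically on $\Omega$ by strong approximation. If $\mathbf G$ has absolute rank at least two, (2.6) follows from [O, Theorem 1.1]. For forms of $SL_2$ it follows from the Gelbart–Jacquet bound and the Jacquet–Langlands correspondence.

We put $A=(4d+2)/\eta$.

## §3. Fibers are Zariski dense

**3.1.** Fix an archimedean place, and write $\bar g\in\mathbf G(\mathbb C)$ for the component of $g$ at that place. For $x=g\mathbf G(k)$ and $y=g'\mathbf G(k)$, let $\mathcal R(x,y)$ be the countable family of varieties
$$\bar g'\,V_0\,\bar g^{-1},\qquad V_0\subsetneq\mathbf G\ \text{ closed, irreducible and defined over }\bar k.$$
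This family does not depend on the choice of $g$ and $g'$. It does not change when $x$ or $y$ is moved by $G^\Sigma$. Degrees are taken in the affine space of matrices. The map $s\mapsto\bar s$ is injective on each fiber, and we write $s\in V$ for $\bar s\in V$.

**Proposition.** *There is a constant $C_0$ such that the following holds. If $Q$ is admissible for $K$ and $m_K(S)\ge Q^{C_0}$, then there are subsets $B(x,y)\subset F=F_K(x,y)$, depending measurably on $Kx$ and $Ky$, such that*

(i) *$\mathbb P(s\in B(x,sx))\ll1/Q$;*

(ii) *every $V\in\mathcal R(x,y)$ of degree at most $Q$ contains at most $|F|/Q$ points of $F\smallsetminus B(x,y)$.*

We need two lemmas. Call a subvariety of $\mathbf G(\mathbb C)$ *invariant* if it is stable under all conjugations.

**3.2. Lemma.** *Let $V\subsetneq\mathbf G(\mathbb C)$ be a nonempty closed subvariety.*

(a) *If $\bar s^{-1}V$ is not invariant, then the set of $x$ with $V\in\mathcal R(x,sx)$ is null.*

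(b) *The elements $z\in\mathbf G(\mathbb C)$ for which $z^{-1}V$ is invariant lie in one coset of the center.*

*Proof.* (a) The condition says that $\bar s^{-1}V=\bar gV_0\bar g^{-1}$ for one of countably many $V_0$. For each $V_0$ this confines $\bar g$ to a coset of a proper algebraic subgroup.

(b) After a translation we may assume that $V$ is invariant. Then $\{l\mid lV=V\}$ is a proper normal subgroup, so it is central. If $z^{-1}V$ is also invariant, this subgroup contains $zhz^{-1}h^{-1}$ for all $h$. Hence $z$ is central. ∎

**3.3. Lemma.** *Let $p$ and $c$ be as in Theorem 2.4. Let $x\mapsto\mathcal A(x)$ be a measurable $K_p$-invariant family of subsets of a compact metric space, of bounded finite cardinality. Suppose that each point of the space belongs to $\mathcal A(x)$ only for a null set of $x$. Then*
$$\int|\mathcal A(x)\cap\mathcal A(cx)|\,d\mu\ll q^{-\eta}\int|\mathcal A(x)|\,d\mu.$$

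*Proof.* Partition the space into finitely many Borel sets $E$ of diameter at most $\varepsilon$, and put $\varphi_E(x)=|\mathcal A(x)\cap E|$. By (2.6), the left side is at most
$$\sum_E\int\varphi_E(x)\varphi_E(cx)\,d\mu\le\sum_E\mu(\varphi_E)^2+O(q^{-\eta})\sum_E\|\varphi_E\|_2^2.$$
Let $\varepsilon\to0$ and use bounded convergence. The last sum tends to $\int|\mathcal A(x)|\,d\mu$. The first sum on the right tends to $\iint|\mathcal A(x)\cap\mathcal A(x')|\,d\mu\,d\mu$, which is zero. ∎

We will apply this to sets of varieties of degree at most $D$. Such a variety is determined by the space of polynomials of degree at most $D$ that vanish on it. It can therefore be regarded as a point of a finite union of Grassmannians.

**3.4. Proof of Proposition 3.1.** Choose a good prime with $Q^A<q\le2Q^A$, and let $c=c_2$ be as in §2.3(b). Put $J=K\cap c^{-1}Kc$. It has the same index $I\le Q^{O(1)}$ in $K$ and in $c^{-1}Kc$.

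Define parameters by descending induction, starting from $D_{d-1}=Q$ and $\alpha_{d-1}=1/Q$:
$$\beta_j=\frac{\alpha_j}{(QI)^2},\qquad D_{j-1}=D_j^2,\qquad\alpha_{j-1}=\frac{\beta_j^2}{5D_j^2}\qquad(1\le j\le d-1).$$
Then $\alpha_0\ge Q^{-O(1)}$. Choose $C_0$ so that $\alpha_0Q^{C_0}\ge Q$.

For a nonempty fiber $F=F_K(x,y)$ we define subsets $\varnothing=B_{-1}\subset B_0\subset\dots\subset B_{d-1}$ inductively. For $V\in\mathcal R(x,y)$ of dimension $j$ and degree at most $D_j$, put
$$w(V)=\frac{|V\cap(F\smallsetminus B_{j-1})|}{|F|}.$$
Call $V$ *heavy* if $w(V)\ge\alpha_j$. Let $B_j$ consist of $B_{j-1}$ and all points of $F$ on heavy varieties of dimension $j$. By construction,
$$|V\cap(F\smallsetminus B_j)|\le\alpha_j|F|\quad\text{if }V\in\mathcal R(x,y),\ \dim V\le j,\ \deg V\le D_j.\tag{3.1}$$
So $B=B_{d-1}$ satisfies (ii).

Put $b_j=\mathbb P(s\in B_j(x,sx))$. The set $B_0$ equals $F$ if $|F|\le1/\alpha_0$, and is empty otherwise. By (2.2), $b_0\le1/(\alpha_0m_K(S))\le1/Q$. To obtain (i) it suffices to prove
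$$b_j\le2b_{j-1}+O(1/Q)\qquad(1\le j\le d-1).\tag{3.2}$$

*Step 1: there are few popular varieties.* Call $V\in\mathcal R(x,y)$ *popular* if it has dimension $j$, degree at most $D_j$, and $w(V)\ge\beta_j$. By Bézout's inequality, two distinct popular varieties meet in at most $D_j^2$ components, each of dimension less than $j$ and degree at most $D_{j-1}$. By (3.1), they share at most $\beta_j^2|F|/5$ points of $F\smallsetminus B_{j-1}$. Hence any $l$ distinct popular varieties satisfy
$$l\beta_j\le\sum w(V)\le1+l^2\beta_j^2/10.$$
This fails for $l=\lceil2/\beta_j\rceil$. So there are at most $2/\beta_j$ popular varieties, and their total weight is at most $2$. In particular, at most $2/\alpha_j$ of them are heavy.

*Step 2: Hecke neighbors rarely share a popular variety.* If $s\notin B_{j-1}(x,sx)$, let $\mathcal A(x,s)$ be the set of varieties $V$ that are popular for $(x,sx)$, contain $s$, and are such that $\bar s^{-1}V$ is not invariant. Otherwise let $\mathcal A(x,s)$ be empty. By (2.2) and Step 1, $\mathbb E|\mathcal A(x,s)|\le2$.

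For fixed $s$, Lemma 3.2(a) shows that Lemma 3.3 applies to $\mathcal A(\cdot,s)$. Integrating over $s$ gives
$$\mathbb P\big(\mathcal A(x,s)\cap\mathcal A(cx,s)\ne\varnothing\big)\ll q^{-\eta}\le1/Q.\tag{3.3}$$

*Step 3: a heavy variety is usually shared.* Given $(x,s)$, write
$$F=F_K(x,sx),\qquad F'=F_K(cx,scx)=F_{c^{-1}Kc}(x,sx).$$
The $J$-class $F_J(x,sx)$ lies in both sets. For a given $x$, call an element $s\in S$ *clean* if it lies neither in $B_{j-1}(x,sx)$ nor in $B_{j-1}(cx,scx)$. A *cell* of $F$ is the set of clean points in one $J$-class that lie on one heavy variety of dimension $j$. There are at most $2I/\alpha_j$ cells.

We discard four events.

1. The element $s$ is not clean. This has probability at most $2b_{j-1}$.
2. The element $s$ lies in a cell with fewer than $\alpha_j|F|/(QI)$ points. By (2.2) this has probability at most $2/Q$.
3. One has $|F_J(x,sx)|<|F'|/(QI)$. By (2.2) for $c^{-1}Kc$, this has probability at most $1/Q$.
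4. The element $s$ is clean, and $\bar s^{-1}V$ is invariant for some heavy $V$ of dimension $j$. By Lemma 3.2(b) this concerns $O(1/\alpha_j)$ points of $F$. A fiber with a clean point has more than $1/\alpha_0$ points. So the probability is $O(\alpha_0/\alpha_j)=O(1/Q)$.

Suppose that $s\in B_j(x,sx)$ and that none of these events occurs. Then $s$ lies on a heavy variety $V$ of dimension $j$, and $V\in\mathcal A(x,s)$. The corresponding cell has at least
$$\frac{\alpha_j|F|}{QI}\ge\frac{\alpha_j|F'|}{(QI)^2}=\beta_j|F'|$$
points. They lie on $V$ and in $F'$, and being clean they avoid $B_{j-1}(cx,scx)$. Since $\mathcal R(cx,scx)=\mathcal R(x,sx)$, the variety $V$ is popular for $(cx,scx)$. Thus $V\in\mathcal A(cx,s)$ as well. Now (3.3) gives (3.2). ∎

## §4. Fibers are well spread modulo a prime

**4.1. Proposition.** *There is a constant $C_1$ such that the following holds. If $Q$ is admissible for $K$ and $m_K(S)\ge Q^{C_1}$, then for some good prime $p$ with $Q^A<q\le2Q^A$, the group $J_p=K^p\times K_p(1)$ satisfies*
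$$\big\|(f_{J_p}-Q^{4d}f_K)_+\big\|_1\ll1/Q.\tag{4.1}$$

We first recall the local estimate of the determinant method.

**4.2. Lemma.** *Let $p$ be good, let $\varphi_1,\dots,\varphi_n$ be monomials in the matrix entries, and let $\kappa_1,\dots,\kappa_n\in K_p$. If the $\kappa_j$ fall into residue classes modulo $p$ of sizes $l_1,l_2,\dots$, then*
$$\operatorname{ord}_p\det\big(\varphi_i(\kappa_j)\big)\ge\tfrac12\sum_r l_r^{1+1/d}-n.$$

*Proof.* The group is smooth over $\mathcal O_p$. So on each residue class the $\varphi_i$ are power series, with coefficients in $\mathcal O_p$, in $d$ parameters that lie in $p\mathcal O_p$.

Consider an $l\times l$ minor whose columns come from one class. It is a convergent integral combination of determinants formed from $l$ distinct monomials in these parameters. There are at most $(e+1)^d$ monomials of degree at most $e$. Hence the minor has order at least
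$$\sum_{i\le l}(i^{1/d}-1)\ge\tfrac12l^{1+1/d}-l.$$
Laplace expansion along the classes finishes the proof. ∎

**4.3. Proof of Proposition 4.1.** Put $P=Q^A$, and let $\mathcal P$ be the set of good primes with $P<q\le2P$. Apply Proposition 3.1 with $P^{d+3}$ in place of $Q$. This determines $C_1$ and gives sets $B(x,y)$.

Call a $J_p$-class of $F=F_K(x,y)$ *large* if it has more than $Q^{4d}|F|/[K:J_p]$ points. By §2.3(a), there are $O(P^dQ^{-4d})$ large classes.

Fix $(x,y)$ with $F\ne\varnothing$ and $|B|\le|F|/2$. Let $h$ be the proportion of $F\smallsetminus B$ that lies in large $J_p$-classes, averaged over $p\in\mathcal P$. We claim that
$$h<1/Q.\tag{4.2}$$

Suppose not. Let $W$ be the space of restrictions to $\mathbf G$ of polynomials over $k$ of degree at most $P$. Its dimension is $n\asymp P^d$. Choose a basis $\varphi_1,\dots,\varphi_n$ consisting of monomials. Take $s_1,\dots,s_n$ independently and uniformly from $F\smallsetminus B$. Let $\gamma_j$ and $\kappa_j$ correspond to $s_j$ as in (2.1), and put
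$$\Delta=\det\big(\varphi_i(\gamma_j)\big)\in k.$$

Given $\gamma_1,\dots,\gamma_j$ with $j<n$, some nonzero function in $W$ vanishes at all of them. Its zero set in $\mathbf G$ has $O(P)$ components, each of degree $O(P)$. By Proposition 3.1(ii), the function vanishes at $\gamma_{j+1}$ with probability $O(P^{-d-2})$. Therefore $\Delta=0$ with probability $O(P^{-2})$.

Let $n_p$ be the number of indices $j$ for which $s_j$ lies in a large $J_p$-class. The average of $n_p$ over $\mathcal P$ is at most $n$ and has expectation $hn\ge n/Q$. So it is at least $n/(2Q)$ with probability at least $1/(2Q)$. We can thus fix a sample for which this average is at least $n/(2Q)$ and $\Delta\ne0$.

The group $\mathbf G\times\mathbf G$ acts on $W$ by translations. It acts with determinant one, because it has no nontrivial characters. By (2.1), at every place we may therefore compute $\Delta$ with $\gamma_j$ replaced by the corresponding component of $(s_j,\kappa_j)$. It follows that $\Delta$ is integral outside $\Sigma$, and that $|\Delta|_v\le(n!)^2e^{nPQ}$ for $v\in\Sigma$. The product formula gives
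$$\sum_{p\in\mathcal P}\operatorname{ord}_p(\Delta)\log q_p\ll nPQ.\tag{4.3}$$

On the other hand, points in one $J_p$-class have congruent $\kappa_j$ modulo $p$. By Lemma 4.2 and convexity,
$$\operatorname{ord}_p(\Delta)+n\gg n_p^{1+1/d}\,Q^4/P.$$
By convexity again, the average of the right side over $\mathcal P$ is $\gg n^{1+1/d}Q^2/P\gg nQ^2$. With (2.5), this shows that the left side of (4.3) is $\gg nPQ^2$. Since $Q$ is large, we have a contradiction, and (4.2) is proved.

By Proposition 3.1(i) and (2.2), the events $s\in B(x,sx)$ and $|B(x,sx)|>|F_K(x,sx)|/2$ have probability $O(1/Q)$. So (4.2) and (2.2) show that, for some $p\in\mathcal P$, the element $s$ lies in a large $J_p$-class with probability $O(1/Q)$.

The class of $s$ is large exactly when $f_{J_p}(x,sx)>Q^{4d}f_K(x,sx)$. By (2.2) for $J_p$, the probability of this event is the integral of $f_{J_p}$ over the set $\{f_{J_p}>Q^{4d}f_K\}$. This gives (4.1). ∎

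## §5. Proof of Theorem 1.4

**5.1.** We first show that $f_K$ is essentially bounded by a power of $Q$. It is important that this power does not depend on $K$.

**Proposition.** *There is a constant $C_2$ such that, if $Q$ is admissible for $K$ and $m_K(S)\ge Q^{C_1}$, then*
$$\big\|(f_K-Q^{C_2})_+\big\|_1\ll1/Q.$$

*Proof.* Take $p$ and $J=J_p$ from Proposition 4.1. Put $K'=K^p\times K'_p$, with $K'_p$ as in §2.3(c). Thus $J\subset K\cap K'$.

If $\psi\in L^2(\Omega)$ is real, $K$-invariant and of mean zero, then (2.6) gives
$$\|\Pi_{K'}\psi\|_2^2=\int_{K'_p}\langle c\psi,\psi\rangle\,dc\ll\Big(\frac1{q+1}+q^{-\eta}\Big)\|\psi\|_2^2.$$
Since $q^{-\eta/2}\le Q^{-2d-1}$, it follows that
$$\langle\varphi,\psi\rangle\le\mu(\varphi)\mu(\psi)+O(Q^{-2d-1})\|\varphi\|_2\|\psi\|_2\tag{5.1}$$
for every real $K'$-invariant $\varphi$ and every real $K$-invariant $\psi$.

Put $u=f_{K'}=\Pi_{K'}f_J$ and $v=\Pi_{K'}f_K$. By (4.1) and Jensen's inequality,
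$$\big\|(u-Q^{4d}v)_+\big\|_1\ll1/Q.\tag{5.2}$$
For fixed $y$, the function $u(\cdot,y)$ is $K'$-invariant and the function $v(\cdot,y)$ is $K$-invariant. Both have integral one.

Let $M=Q^{4d+2}$. Apply (5.1) in the variable $x$ to $\varphi=\sqrt u\,1_{\{u>M\}}$ and $\psi=\sqrt v$. These have norm at most one, and $\mu(\varphi)\le M^{-1/2}$. Integrating over $y$, we get
$$\iint_{u>M}\sqrt{uv}\ll Q^{-2d-1}.$$
Since $\min(u,Q^{4d}v)\le Q^{2d}\sqrt{uv}$, this and (5.2) give
$$\mathbb P\big(f_{K'}(x,sx)>M\big)=\iint_{u>M}u\ll1/Q.$$

Choose $C_2$ so that $[K':J]M\le Q^{C_2}$. By (2.2) and (2.3),
$$\iint_{f_J>Q^{C_2}}f_J=\mathbb P\big(f_J(x,sx)>Q^{C_2}\big)\le\mathbb P\big(f_{K'}(x,sx)>M\big)\ll1/Q.$$
The proposition follows because $f_K=\Pi_Kf_J$. ∎

**5.2.** To obtain an asymptotic formula, we apply the upper bound on a deep cover. That cover projects onto many almost independent copies of $X$.

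Let $Q$ be admissible for $K$. Put $A'=\max(2,(C_2+2)/\eta)$, and choose a good prime $p$ with $Q^{A'}<q\le2Q^{A'}$. With $c_i$ as in §2.3(b), set
$$K_i=c_iKc_i^{-1}\quad(1\le i\le q),\qquad J=K^p\times K_p(2n_0).$$
Then $J\subset K_i$ for all $i$, the number $2Q$ is admissible for $J$, and $[K:J]\le Q^{O(1)}$. Hence there is a constant $C_3$ such that
$$m_K(S)\ge Q^{C_3}\tag{5.3}$$
implies $m_J(S)\ge(2Q)^{C_1}$.

Assume (5.3). Proposition 5.1 for $J$ gives a decomposition into nonnegative functions
$$f_J=\varphi+\psi,\qquad\varphi\ll Q^{C_2},\qquad\|\psi\|_1\ll1/Q.$$
Let $\varphi_0$ be $\varphi$ minus its mean in $y$. Since $\|\varphi\|_1\le1$, we have $\|\varphi_0\|_2^2\ll Q^{C_2}$.

On functions of mean zero, (2.6) gives $\|\Pi_{K_i}\Pi_{K_j}\|\ll q^{-\eta}$ for $i\ne j$. By Schur's test, $\sum_i\Pi_{K_i}$ has norm $O(1+q^{1-\eta})$ on that space. Therefore
$$\frac1q\sum_i\|\Pi_{K_i}\varphi_0\|_2^2\ll q^{-\eta}Q^{C_2}\le Q^{-2}.$$
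Now $f_{K_i}=\Pi_{K_i}f_J$, and $f_J$ has mean one in $y$. So for some $i$,
$$\|f_{K_i}-1\|_1\le\|\Pi_{K_i}\varphi_0\|_2+2\|\psi\|_1\ll1/Q.$$
By (2.4), the left side equals $\|f_K-1\|_1$.

Finally, under the hypothesis of Theorem 1.4 with $C\ge C_3$, take $Q=m(S)^{1/C_3}\ge\log R$. If $Q$ is large enough to be admissible, we have shown that $\|f_K-1\|_1\ll m(S)^{-1/C_3}$. If not, the same bound holds because $\|f_K-1\|_1\le2$. Increasing $C$ to absorb the implied constant proves the theorem. ∎

## §6. Borel–Cantelli-type results and logarithm laws

**6.1. Proof of Theorem 1.5.** For $j\in\mathbb N$, consider the sets $S_t$ with $j^{3C}\le m(S_t)<(j+1)^{3C}$. If there are any, let $S_j^-$ be their intersection and $S_j^+$ their union. These are Borel sets with measure between $j^{3C}$ and $(j+1)^{3C}$. For large $j$ they satisfy $\log\|S_j^\pm\|\le(j+1)^{3C/(C+1)}$, so Theorem 1.4 applies to them.

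By Markov's inequality, the set of pairs with
$$\big|N_{S_j^\pm}(x,y)/m(S_j^\pm)-1\big|>1/j$$
has measure $O(j^{-2})$. Almost every pair lies in only finitely many of these sets. The theorem follows from $N_{S_j^-}\le N_{S_t}\le N_{S_j^+}$ and $m(S_j^\pm)=m(S_t)(1+O(1/j))$. ∎

**6.2. Proof of Corollary 1.6.** The sequence is separated, so $\|f_t\|\to\infty$ and hence $E_T\to\infty$. After discarding finitely many indices, the sets $B(r_t)f_t$ are disjoint. Theorem 1.5 applies to $S_T=\bigcup_{t\le T}B(r_t)f_t$, whose measure is $E_T+O(1)$.

The inequality $\operatorname{dist}(f_tx,y)<r_t$ means that $y=bf_tx$ for some $b\in B(r_t)$. For fixed $y$ and large $t$, this $b$ is unique. So the quantity to be estimated is $N_{S_T}(x,y)+O_{x,y}(1)$.

For the logarithm law take $r_t=t^{-\beta}$. Use the first assertion when $0<\beta<1/\dim G$, and the convergence half of the Borel–Cantelli lemma when $\beta>1/\dim G$. ∎

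**6.3. Proof of Theorem 1.7.** In the archimedean part of $G$, choose a complement to the Lie algebra of $H$. Let $Z_\delta$ be the exponential of the ball of radius $\delta$ in this complement. Since $H$ is closed, for small $\delta$ multiplication identifies $Z_\delta\times H$ with an open subset of $G$. Under this identification $m$ is the product of a smooth positive density and $\nu$. Therefore, for $\beta>0$ and large $T$, the set $S(\beta,T)=Z_{T^{-\beta}}H_T$ satisfies
$$m\big(S(\beta,T)\big)=T^{a-\beta\dim Y+o(1)},\qquad\|S(\beta,T)\|\ll T.$$

If $\beta>a/\dim Y$, the mean value of $N_{S(\beta,T)}$ is at most a negative power of $T$. If $\beta<a/\dim Y$, Theorem 1.4 shows that $N_{S(\beta,T)}$ vanishes on a set whose measure is at most a negative power of $T$. Apply the Borel–Cantelli lemma along $T=2^j$. For almost every $(g,g')$, every positive rational $\beta\ne a/\dim Y$, and all large $j$, we obtain
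$$g'\Gamma g^{-1}\cap S(\beta,2^j)\ne\varnothing\iff\beta<a/\dim Y.\tag{6.1}$$

For (a), put $u=g^{-1}H$ and $v=g'^{-1}H$. Consider the conditions $\operatorname{dist}(\gamma u,v)\le\delta$ and $\|\gamma\|\le T$. They are equivalent to $g'\gamma g^{-1}\in Z_\delta H_T$, up to multiplying $\delta$ and $T$ by constants that depend on $g$ and $g'$. So (a) follows from (6.1).

For (b), note that $\operatorname{dist}(H_Tx,y)<\delta$ means $y\in B(\delta)H_Tx$. The sets $B(\delta)H_T$ and $Z_\delta H_T$ contain one another up to constant factors in $\delta$ and $T$. So (b) also follows from (6.1).

For (c), the case $\beta>a/\dim Y$ is unchanged. Let $\beta<a/\dim Y$ and $\Gamma''=\Gamma\cap\Gamma'$. Let $f,f',f''$ be the counting functions of $S(\beta,T)$ for $\Gamma,\Gamma',\Gamma''$, normalized to have mean one. Then $f''\le[\Gamma:\Gamma'']f$, and $f'$ is an average of $f''$. By Theorem 1.4, $f'$ is the sum of a function bounded independently of $T$ and a function of $L^1$-norm $O(T^{-\theta})$, for some $\theta>0$.

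Let $\sigma$ be the measure in the statement, and put $l=\lfloor\varepsilon\log T\rfloor$. Since $f'$ has mean one in $x$, the function
$$\int f'(hx,y)\,d\sigma^{*l}(h)$$
differs from $1$ in $L^1$ by at most a negative power of $T$. Wherever it is positive, $y\in Z_{T^{-\beta}}H_{T^{1+O(\varepsilon)}}\,x$. We conclude as before and let $\varepsilon\to0$. ∎

## §7. Concluding remarks and open questions

**7.1.** The size of $S$ enters the proof only through the height bound (4.3). We do not know whether the power of $\log R$ in Theorem 1.4 can be removed. Removing it would sharpen Theorem 1.7 to an exact Khintchine-type dichotomy.

**7.2.** Both points in Theorem 1.4 have to be random. For a fixed $x$, one can take $S$ to be a large piece of the preimage of a small ball under $s\mapsto sx$. It would be interesting to find Diophantine conditions on $u$ and $v$ under which Theorem 1.7(a) holds.

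**7.3.** Arithmeticity is used both for the Hecke operators and for the product formula. The statement of Theorem 1.4 makes sense for every lattice, and we do not know whether it holds for a nonarithmetic lattice in $SL_2(\mathbb R)$.

## References

[BL] J. Bourgain and E. Lindenstrauss, *Entropy of quantum limits*, Comm. Math. Phys. **233** (2003).

[BP] E. Bombieri and J. Pila, *The number of integral points on arcs and ovals*, Duke Math. J. **59** (1989).

[COU] L. Clozel, H. Oh and E. Ullmo, *Hecke operators and equidistribution of Hecke points*, Invent. Math. **144** (2001).

[D] D. Dolgopyat, *Limit theorems for partially hyperbolic systems*, Trans. Amer. Math. Soc. **356** (2004).

[F] H. Furstenberg, *A note on Borel's density theorem*, Proc. Amer. Math. Soc. **55** (1976).

[FGN] M. Frączyk, A. Gorodnik and A. Nevo, *Automorphic density estimates and optimal approximation exponents*, arXiv:2402.15875.

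[GGN1] A. Ghosh, A. Gorodnik and A. Nevo, *Diophantine approximation and automorphic spectrum*, Int. Math. Res. Not. (2013).

[GGN2] A. Ghosh, A. Gorodnik and A. Nevo, *Best possible rates of distribution of dense lattice orbits in homogeneous spaces*, J. Reine Angew. Math. **745** (2018).

[GJ] S. Gelbart and H. Jacquet, *A relation between automorphic representations of GL(2) and GL(3)*, Ann. Sci. École Norm. Sup. **11** (1978).

[HB] D. R. Heath-Brown, *The density of rational points on curves and surfaces*, Ann. of Math. **155** (2002).

[HV] H. Helfgott and A. Venkatesh, *How small must ill-distributed sets be?*, in: Analytic Number Theory, Cambridge Univ. Press, 2009.

[IM] N. Iwahori and H. Matsumoto, *On some Bruhat decomposition and the structure of the Hecke rings of p-adic Chevalley groups*, Publ. Math. IHÉS **25** (1965).

[JK] S. Jana and A. Kamber, *Optimal Diophantine exponents for SL(n)*, Adv. Math. **443** (2024).

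[JL] H. Jacquet and R. P. Langlands, *Automorphic forms on GL(2)*, Lecture Notes in Math. 114, Springer, 1970.

[KM] D. Kleinbock and G. A. Margulis, *Logarithm laws for flows on homogeneous spaces*, Invent. Math. **138** (1999).

[KS] D. Kelmer and P. Sarnak, *Strong spectral gaps for compact quotients of products of PSL(2,ℝ)*, J. Eur. Math. Soc. **11** (2009).

[KY] D. Kelmer and S. Yu, *Shrinking target problems for flows on homogeneous spaces*, Trans. Amer. Math. Soc. **372** (2019).

[O] H. Oh, *Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants*, Duke Math. J. **113** (2002).

[PR] V. Platonov and A. Rapinchuk, *Algebraic groups and number theory*, Academic Press, 1994.

[S] W. M. Schmidt, *A metrical theorem in geometry of numbers*, Trans. Amer. Math. Soc. **95** (1960).

[Sa] P. Salberger, *Counting rational points on projective varieties*, Proc. London Math. Soc. **126** (2023).

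[SX] P. Sarnak and X. Xue, *Bounds for multiplicities of automorphic representations*, Duke Math. J. **64** (1991).

[W] M. Walsh, *The algebraicity of ill-distributed sets*, Geom. Funct. Anal. **24** (2014).
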